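# The Hierarchy of Local Decision Is Strict

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the hierarchy of local decision of Feuilloley, Fraigniaud and Hirvonen (2016), a prover and a disprover take turns assigning $O(\log n)$-bit certificates to the nodes of a network, and a constant-round distributed algorithm determines the winner. It has been open since its introduction whether this hierarchy is infinite. We show that it is strict at every level, already on unlabeled graphs. For each $k$, some graph property can be decided in $k$ moves with one-bit certificates, but requires $n^{\Omega(1/k)}$ bits in $k-1$ moves. Between $O(k)$ moves and $k$ moves, the gap becomes linear in $n$. The same construction shows that the round hierarchy of distributed Arthur–Merlin proofs is infinite.

Our starting point is the recently established rigidity of the Walsh–Hadamard matrix. It provides hard two-party problems whose inputs are far too long to be encoded in the network. We shorten these inputs by random sampling, without changing the number of moves in either the upper or the lower bound.

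**Keywords.** Distributed decision, Alternation hierarchies, Local certification, Interactive proofs, Communication complexity.

## 1 Introduction

This paper determines whether each additional quantifier alternation makes local distributed algorithms more powerful when certificates have logarithmic size.

**What is being asked?** Two players, Eve and Adam, disagree on whether a network has a certain property. They take turns writing certificates on its nodes. Afterwards, every node inspects a neighborhood of constant radius, and Eve wins if all nodes accept. The nodes have unique identifiers and unbounded computation time. The properties that can be decided in this way with $k$ moves and $O(\log n)$-bit certificates form the class $\Lambda_k$. The question is whether the chain $\Lambda_0\subseteq\Lambda_1\subseteq\Lambda_2\subseteq\cdots$ stabilizes.

**Where is the difficulty?** The usual way to prove a lower bound is to cut the network in two and appeal to communication complexity. Until very recently, no suitable bounds were known for two-party protocols with several alternations. There is also a second obstacle. One move contains about $n\log n$ bits in total, while the whole graph contains at most $n^2$. The standard hard functions are easy in this regime. For instance, the inner product of two $n^2$-bit strings can be decided in three moves of $n$ bits.

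### 1.1 Background

**Alternation in distributed computing.** Reiter introduced alternation for distributed finite-state machines and showed that it yields exactly monadic second-order logic (see [Rei17, Ch. 3]). The corresponding hierarchy is strict, ultimately by a theorem of Matz, Schweikardt and Thomas [MST02] (see [Rei17, Ch. 6]).

Inspired by that model, Feuilloley, Fraigniaud and Hirvonen [FFH16] defined the classes $\Lambda_k$. Their first level corresponds to the logarithmic locally checkable proofs of Göös and Suomela [GS16]. They proved that $\Lambda_0\subsetneq\Lambda_1\subsetneq\Lambda_2$, and that some decidable properties lie outside all levels, but left the higher separations open. The question of infiniteness is restated in [Rei17, §1.1.2], [Rei24] and [MRST26].

Neighboring models are better understood. With unbounded, identifier-independent certificates, the hierarchy collapses to its second level [BDFO18]. It is infinite when identifiers are only locally unique and resources are bounded in terms of a node's neighborhood [Rei24]. It is also infinite for constant-size certificates in anonymous networks [MRST26]. Both infiniteness results go back to [MST02], and neither covers global identifiers with logarithmic certificates. Replacing Adam by a source of public random bits gives the distributed interactive proofs of Kol, Oshman and Saxena [KOS18].

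**Alternation in communication complexity.** Feuilloley and Hirvonen [FH18] related the classes $\Lambda_k$ to the communication hierarchy of Babai, Frankl and Simon [BFS86], and presented this as evidence that separations would be hard. Razborov [Raz89] had shown that lower bounds for the communication hierarchy follow from matrix rigidity (see also [Lok01]).

In 2026, the required rigidity of the Walsh–Hadamard matrix was obtained by Cao, Qi and Wang [CQW26] and by Kominers and Thaler, building on geometric results of OpenAI. An account is given in [Wun26, §1.1]. We use a version of this result due to Wunderlich [Wun26].

### 1.2 Contributions

We prove that $\Lambda_{k-1}\subsetneq\Lambda_k$ for every $k\ge1$, and that $\Lambda_k$ is not closed under complementation. In both separations, one bit per node suffices on the easy side, while a power of $n$ is necessary on the hard side. We also show that the hierarchy is infinite for every sublinear certificate size, and that distributed Arthur–Merlin proofs do not collapse to any fixed number of rounds.

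The central observation is that two different parameters control the argument. Consider a two-party game with $k$ moves of $t$ bits. To make inner product hard for such games through rigidity, one needs inputs of $t^{\Theta(k)}$ bits. However, everything that a party contributes to the game fits into a table of $2^{kt}$ bits. A random submatrix with $2^{O(kt)}$ rows and columns therefore remains hard. Its inputs have only $O(kt)$ bits, and it inherits every upper bound for inner product. This is short enough to be encoded in a graph.

This step is an instance of hardness condensation [BS06], which has been studied for deterministic communication in [Hru25, Mac26]. The sampling lemma behind it is known from work on dense constraint systems and free games [GGR98, BHHS11, AIM14]. We include a proof of the form we need.

Apart from two classical probabilistic facts, the only result we use without proof is Theorem 2.1. It comes from a recent preprint, and all our lower bounds depend on it. The separating properties are decidable, but they are found by exhaustive search, and we do not claim that they are efficiently decidable.

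### 1.3 Outline

Section 2 fixes the definitions and Section 3 states the results. Section 4 derives them from four propositions. The two propositions on communication are proved in Sections 5 to 7, and the two on graphs in Section 8. Section 9 lists open questions.

## 2 Preliminaries

We write $[p]=\{1,\dots,p\}$ and take logarithms to base two. Constants hidden in asymptotic notation may depend on the number of moves and on the protocol under consideration.

We use Hoeffding's inequality in the following form. The mean of $q$ independent samples of a $[0,1]$-valued random variable exceeds its expectation by more than $\gamma$ with probability at most $\exp(-2q\gamma^2)$. The same bound holds for deviations below the expectation.

### 2.1 Distributed protocols

Graphs are finite, simple, undirected, connected and unlabeled, and $n$ denotes their number of nodes. A *graph property* is a set of graphs closed under isomorphism. The nodes receive distinct identifiers from a range that is polynomial in $n$ and includes $[n]$.

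A *pattern* is a word $\pi\in\{\exists,\forall,\mathsf R\}^k$. Its letters stand for moves of Eve, Adam and Chance, and we associate them with the operators maximum, minimum and uniform average, respectively. A pattern is *alternating* if $\exists$ and $\forall$ alternate in it and its last letter is $\exists$. The empty pattern also counts as alternating. *Arthur–Merlin* patterns are defined in the same way, with $\mathsf R$ in place of $\forall$.

A *protocol* consists of a pattern $\pi$, a *size* $s(n)\ge1$, and a *verifier* of constant radius $r\ge1$. Each move $c_i$ assigns an $s(n)$-bit certificate to every node. The verifier then accepts or rejects at each node $v$, as a function of the *view* of $v$. This is the subgraph induced by the nodes at distance at most $r$ from $v$, rooted at $v$, together with their identifiers and certificates. The *value* of the protocol is
$$
Q_1c_1\;Q_2c_2\cdots Q_kc_k\;\;\mathbf 1[\text{all nodes accept}],
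$$
where $Q_i$ is the operator associated with $\pi_i$. The protocol *decides* a property $L$ if, under every identifier assignment, the value is at least $2/3$ on the graphs in $L$ and at most $1/3$ on all others. Without moves of Chance, the value is always $0$ or $1$.

Let $\Lambda_k[s]$ be the class of properties decided by an alternating $k$-move protocol of size $O(s)$ with a computable verifier. Define $\mathrm{dAM}_k[s]$ analogously for Arthur–Merlin patterns. The *hierarchy of local decision* consists of the classes $\Lambda_k=\Lambda_k[\log n]$. We write $\text{co-}\Lambda_k$ for the class of their complements.

The definition in [FFH16] also permits input labels, and it bounds the length of certificates instead of fixing it. Neither difference matters here. Our properties ignore labels, strings of length at most $s$ can be encoded with $s+1$ bits, and a one-bit verifier can read just the first bit of each certificate, treating the empty string as $0$.

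### 2.2 Two-party games

A *$(k,t)$-game* on a finite domain $X\times Y$ consists of a pattern of length $k$ and two predicates
$$
A\colon X\times\{0,1\}^{kt}\to\{0,1\},\qquad B\colon Y\times\{0,1\}^{kt}\to\{0,1\},
$$
which we regard as tests performed by Alice and Bob. Its value on $(x,y)$ is
$$
Q_1u_1\cdots Q_ku_k\;\;A(x,u)\,B(y,u),
$$
where $u=(u_1,\dots,u_k)$ and each $u_i$ ranges over $\{0,1\}^t$. The *outcome* is $1$ if the value is at least $2/3$, it is $0$ if the value is at most $1/3$, and it is $\bot$ otherwise.

The *error* of a game for a function $f\colon X\times Y\to\{0,1\}$ is the fraction of pairs on which the outcome differs from $f$. The game *computes* $f$ if its error is zero. Since the predicates may ignore bits, a $(k,t)$-game can be viewed as a $(k,t')$-game for any $t'\ge t$.

We say that $f$ has *$N$-bit inputs* if $X=Y=\{0,1\}^N$, and write $\neg f$ for $1-f$. Adding dummy input bits does not affect which kinds of games can compute a function. A *rectangle* is the indicator function of a set $X'\times Y'\subseteq X\times Y$.

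### 2.3 Rigidity

Let $\mathrm{IP}_m(x,y)=\sum_{i=1}^m x_iy_i \bmod 2$, and let $H_m(x,y)=(-1)^{\mathrm{IP}_m(x,y)}$.

**Theorem 2.1** (Wunderlich [Wun26, Thm 1.2]). *There is a constant $c>0$ such that the following holds for all sufficiently large $m$. Let $Z$ be a $2^m\times2^m$ integer matrix without zero entries, and suppose that $H_m(x,y)Z(x,y)<0$ for at most one third of all pairs $(x,y)$. Then*
$$
\log(2+\operatorname{rank}Z)\cdot\log\bigl(2+\max_{x,y}|Z(x,y)|\bigr)\;\ge\;c\sqrt m,
$$
*where the rank is taken over the reals.*

## 3 Separation results

All lower bounds below hold even for verifiers that are not computable and that know $n$. All upper bounds use computable verifiers.

**Theorem 3.1** (Main result). *For every $k\ge1$, there is a decidable graph property $L_k$ such that:*

1. *$L_k$ is decided by an alternating $k$-move protocol with one-bit certificates, whose verifier ignores the identifiers.*
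2. *No alternating $(k-1)$-move protocol of size $O(n^{1/(400k)})$ decides $L_k$.*
3. *No alternating $k$-move protocol of size $O(n^{1/(400k)})$ decides the complement of $L_k$.*

If the numbers of moves differ by a constant factor, the gap in size becomes linear, and the result extends to randomized protocols.

**Theorem 3.2.** *Let $k\ge1$ and $K=168k+1$. There are decidable graph properties $L'_k$ and $L''_k$ such that:*

1. *$L'_k$ is decided by an alternating $K$-move protocol with one-bit certificates.*
2. *$L''_k$ is decided by an Arthur–Merlin $K$-move protocol of size $O(\log n)$.*
3. *Neither property is decided by a $k$-move protocol of size $o(n)$, whatever its pattern.*

The last bound is tight for $L''_k$, which lies in $\Lambda_1[n]$ (see Remark 8.1). The two theorems immediately give the following.

**Corollary 3.3.** *The hierarchy of local decision is strict:*
$$
\Lambda_0\subsetneq\Lambda_1\subsetneq\Lambda_2\subsetneq\Lambda_3\subsetneq\cdots.
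$$
*For every $k\ge1$, the classes $\Lambda_k$ and $\text{co-}\Lambda_k$ are incomparable. Moreover, the hierarchy $(\Lambda_k[s])_k$ is infinite whenever $1\le s(n)=o(n)$, and the hierarchy $(\mathrm{dAM}_k[s])_k$ is infinite whenever $\log n\le s(n)=o(n)$.*

## 4 Top-level proofs

For the rest of the paper, fix $k\ge1$, and set $K=168k+1$ and $\delta=1/(2K)$. Note that $\delta>1/(400k)$.

### 4.1 Separations with short inputs

The essential feature of the next two statements is that the input length is only quadratic in the move length of the easy game.

**Proposition 4.1.** *For every sufficiently large perfect square $w$, there is a function with $3kw^2$-bit inputs that is computed by an alternating $(K,w)$-game and by an Arthur–Merlin $(K,w)$-game, but not by any $(k,w^2)$-game.*

**Proposition 4.2.** *For infinitely many $t$, there is a function $g$ with $3kt^2$-bit inputs such that $g$ is computed by an alternating $(k,t)$-game, but $\neg g$ is not computed by any alternating $(k,\lfloor t^{1+\delta}\rfloor)$-game.*

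### 4.2 Dumbbells

A graph is *asymmetric* if it has no nontrivial automorphism. Almost all graphs on $[p]$ are connected and asymmetric [ER63]. For large $p$, they thus fall into at least
$$
2^{\binom p2-1}/p!\;\ge\;2^{p^2/4+1}
$$
isomorphism classes. Fix a threshold beyond which this holds, and call $p$ *admissible* if it exceeds the threshold and is divisible by $4$.

For admissible $p$, we can compute by enumeration a list of pairwise nonisomorphic asymmetric graphs on $[p]$,
$$
C_{\mathrm{left}}(z)\ \text{ and }\ C_{\mathrm{right}}(z),\qquad z\in\{0,1\}^{p^2/4}.
$$
We call them *code graphs*. Any isomorphic copy of a code graph determines a side, a string $z$, and a unique numbering of its nodes by $[p]$.

A *dumbbell* of *width* $p$ with *inputs* $x,y$ is built as follows.

- Take disjoint copies of $C_{\mathrm{left}}(x)$ and $C_{\mathrm{right}}(y)$. Their nodes are the left and right *ports*.
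- On each side, add a *hub* adjacent to all ports of that side, and a *leaf* adjacent only to the hub.
- For each $i\in[p]$, join the two ports numbered $i$ by a path, called *wire* $i$. Each wire has one or more *inner nodes* of its own.

We write $G_\ell(x,y)$ for the dumbbell in which every wire has exactly $\ell$ inner nodes. Two-sided constructions of this kind are standard in local certification, see [GS16, FH18].

Consider a family of functions, each with $p^2/4$-bit inputs for a different admissible $p$. A graph property $L$ *represents* the family if, for each member $f$, a dumbbell of the corresponding width with inputs $x,y$ lies in $L$ exactly when $f(x,y)=1$.

**Proposition 4.3** (From games to protocols). *Let $\pi$ be a pattern of length $\kappa\ge1$ that ends in $\exists$, and let $T$ be a decidable set of integers $t$ for which $p=4\kappa t$ is admissible. Suppose that from $t\in T$ one can compute a $(\kappa,t)$-game with pattern $\pi$ that computes a function $f_t$ with $p^2/4$-bit inputs.*

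1. *If $\pi$ does not contain $\mathsf R$, then some decidable property representing $(f_t)_{t\in T}$ has a protocol with pattern $\pi$, one-bit certificates, and a verifier that ignores the identifiers.*
2. *In any case, some decidable property representing $(f_t)_{t\in T}$ has a protocol with pattern $\pi$ and size $O(\log n)$.*

*Both verifiers are computable.*

**Proposition 4.4** (From protocols to games). *Suppose that $L$ is decided by a protocol of size $s$ and radius $r$, with a pattern of length $\kappa\ge0$. Let $p$ be admissible and $n=(2r+2)p+4$. Then the function $(x,y)\mapsto\mathbf 1[G_{2r}(x,y)\in L]$ on $p^2/4$-bit inputs is computed by a $(\kappa,\,n\,s(n))$-game with the same pattern.*

### 4.3 Proving the theorems

*Proof of Theorem 3.1.* Let $T$ be the set of all $t$ such that $p=4kt$ is admissible and a function as in Proposition 4.2 exists. This set is infinite. For a given $t$, only finitely many functions and games have to be examined. Hence $T$ is decidable, and for $t\in T$ we can compute such a function $g_t$ together with its $(k,t)$-game.

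Since $3kt^2\le p^2/4$, we may pad the inputs of $g_t$ to length $p^2/4$. Proposition 4.3(1) then gives a decidable property $L_k$ that represents $(g_t)_{t\in T}$ and satisfies item 1.

Suppose that item 3 fails. We apply Proposition 4.4 to the complement of $L_k$. As $n=O(t)$, it yields alternating $(k,t')$-games for the functions $\neg g_t$, with $t'=O(t^{1+1/(400k)})$. For large $t\in T$ we have $t'\le\lfloor t^{1+\delta}\rfloor$, contradicting the choice of $g_t$.

Suppose that item 2 fails. In the same way, we obtain alternating $(k-1,t')$-games for the functions $g_t$. Exchange the roles of Eve and Adam in such a game, and append a move in which Eve names Alice or Bob. The named party accepts exactly if its original test fails, and the other party always accepts. This is an alternating $(k,t')$-game for $\neg g_t$, which gives the same contradiction. ∎

*Proof of Theorem 3.2.* Let $T$ be the set of sufficiently large perfect squares. For $w\in T$, exhaustive search finds a function $f_w$ as in Proposition 4.1, together with its two $(K,w)$-games. We pad its inputs to length $(4Kw)^2/4$. Applying Proposition 4.3(1) to the alternating games gives $L'_k$. Applying Proposition 4.3(2) to the Arthur–Merlin games gives $L''_k$.

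Suppose that either property has a $k$-move protocol of size $o(n)$. Proposition 4.4, with $n=\Theta(w)$, then yields $(k,o(w^2))$-games for the functions $f_w$. This is impossible for large $w$. ∎

## 5 Inner product as a source of hardness

We first show that inner product is easy with many moves and hard on average with few.

### 5.1 Many moves

The first game below is the usual divide-and-conquer game for parity. The second is the sum-check protocol [LFKN92], as used in communication complexity by Aaronson and Wigderson [AW09].

**Lemma 5.1.** *Fix $j\ge1$. For all sufficiently large $v$, the function $\mathrm{IP}_{v^j}$ is computed by an alternating $(2j+1,v^2)$-game and by an Arthur–Merlin $(2j+1,v^2)$-game.*

*Proof.* The alternating game maintains an interval of coordinates and a claimed value for the inner product over that interval. Initially, the interval contains all coordinates and the claim is $1$.

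In each of $j$ rounds, the interval is divided into $v$ equal parts. Eve makes claims for the first $v-1$ parts, and the last claim is defined so that all $v$ sum to the current claim modulo $2$. Adam then selects a part. Eve can keep a true claim true, and Adam can keep a false claim false.

At the end, there remain a single coordinate $i$ and a claim $c$, both determined by the moves. Eve announces two bits $\alpha,\beta$. Alice checks that $\alpha=x_i$ and $\alpha\beta=c$, and Bob checks that $\beta=y_i$.

For the Arthur–Merlin game, let $\mathbb F$ be the smallest field of characteristic two with at least $6jv$ elements. Choose $S\subseteq\mathbb F$ of size $v$, and index the coordinates by $S^j$. Let $\tilde x$ and $\tilde y$ be the polynomials of degree less than $v$ in each of $j$ variables that extend $x$ and $y$. Then $\mathrm{IP}(x,y)=\sum_{z\in S^j}\tilde x(z)\tilde y(z)$ in $\mathbb F$.

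In round $i\in[j]$, Eve sends a univariate polynomial $P_i$ of degree at most $2v-2$, and Chance picks $c_i\in\mathbb F$. Finally, Eve announces $\alpha,\beta\in\mathbb F$. Bob checks that $\beta=\tilde y(c_1,\dots,c_j)$. Alice checks that $\alpha=\tilde x(c_1,\dots,c_j)$ and that
$$
\sum_{z\in S}P_1(z)=1,\qquad \sum_{z\in S}P_{i+1}(z)=P_i(c_i)\ \ (i<j),\qquad P_j(c_j)=\alpha\beta .
$$
Every move has $O(v\log v)$ bits, which is at most $v^2$ for large $v$.

If the inner product is $1$, Eve always wins by sending
$$
P_i^*(\xi)=\sum_{z\in S^{j-i}}(\tilde x\tilde y)(c_1,\dots,c_{i-1},\xi,z).
$$
Suppose that the inner product is $0$ and all tests succeed. Then $P_1\ne P_1^*$, whereas $P_j(c_j)=P_j^*(c_j)$. Moreover, for $i<j$, the inequality $P_i(c_i)\ne P_i^*(c_i)$ forces $P_{i+1}\ne P_{i+1}^*$. So in some round, $P_i$ and $P_i^*$ are distinct but agree at $c_i$. Under any strategy of Eve, this has probability at most $j(2v-2)/|\mathbb F|\le1/3$. ∎

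### 5.2 Few moves

The next lemma follows the route from rigidity to alternation of [Raz89, Lok01]. We remove the moves of Chance by sampling, as in [New91], and then apply the probabilistic polynomials of [BRS91, Tar93].

**Lemma 5.2.** *For all sufficiently large $t$, every $(k,t)$-game has error greater than $1/5$ for $\mathrm{IP}_m$, where $m=t^{21k}$.*

*Proof.* Suppose that some $(k,t)$-game has error at most $1/5$.

*Step 1: Thinning out the moves of Chance.* A *position* is a sequence of at most $k$ moves. There are fewer than $2^{kt}$ nonterminal positions. At each position where Chance is to move, sample $q=50k^2(kt+6)$ successors independently and uniformly. In the *thinned game*, Chance averages over these samples only.

Fix a pair $(x,y)$. At a given position of Chance, consider the mean of the original values of the sampled successors. It differs from the original value of the position by more than $1/(10k)$ with probability at most $2\exp(-kt-6)$. With probability at least $19/20$, no such deviation occurs anywhere. In that case, by induction on $h$, the original and thinned values differ by at most $h/(10k)$ at every position with $h$ moves remaining.

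By averaging, we can fix the samples so that the two games have values within $1/10$ of each other on at least $19/20$ of all pairs. The statement "the thinned value is at least $1/2$" then agrees with $\mathrm{IP}_m$ on a fraction of at least $1-\frac15-\frac1{20}=\frac34$ of the pairs.

*Step 2: Passing to a formula.* All values in the thinned game belong to the set $\Theta$ of multiples of $q^{-k}$ in $[0,1]$. This set contains $1/2$ because $q$ is even. For $\theta\in\Theta$, the statement "the thinned value of this position is at least $\theta$" can be expressed as follows.

- At a terminal position, it is a rectangle.
- At a position of Eve or Adam, it is the disjunction or the conjunction, respectively, of the same statement over all successors.
- At a position of Chance, it is a disjunction over all $(\theta_1,\dots,\theta_q)\in\Theta^q$ of mean at least $\theta$. Each disjunct is the conjunction, over $i\in[q]$, of the statements that the $i$-th sampled successor has thinned value at least $\theta_i$.

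We obtain an AND/OR formula over rectangles that agrees with $\mathrm{IP}_m$ on at least $3/4$ of the pairs. Its depth is at most $d=2k$, and its fan-in is at most $2^\tau$ for an integer $\tau=O(t\log t)$. It has fewer than $2^{d\tau}$ gates.

*Step 3: Passing to a polynomial.* Let $\rho=6(d\tau+4)$, and consider an OR gate with inputs $z_i$. For each $j\in[\tau+1]$, draw $\rho$ independent subsets of the inputs, including each input independently with probability $2^{-j}$. Replace the gate by
$$
1-\prod_S\Bigl(1-\sum_{i\in S}z_i\Bigr),
$$
where $S$ ranges over all $E=(\tau+1)\rho$ subsets drawn.

This expression is $0$ if all inputs are $0$. If $h\ge1$ inputs equal $1$, choose $j$ such that $\mu=h2^{-j}$ lies in $(\frac14,\frac12]$. A subset drawn for this $j$ contains exactly one true input with probability at least $\mu(1-\mu)\ge1/8$, and then the expression is $1$. On any fixed Boolean input, the replacement is therefore wrong with probability at most $(7/8)^\rho\le2^{-d\tau-4}$. AND gates are replaced dually, by $\prod_S\bigl(1-\sum_{i\in S}(1-z_i)\bigr)$.

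For a fixed pair $(x,y)$, with probability at least $15/16$, every replacement is correct on the inputs that its gate receives in the original formula. The composed polynomial then equals the formula on $(x,y)$. Fixing the subsets suitably, we get an integer matrix $P$ that agrees with $\mathrm{IP}_m$ on a fraction of at least $\frac34-\frac1{16}>\frac23$ of the pairs.

*Step 4: Applying rigidity.* Define the *weight* of an integer matrix as the least sum of absolute coefficients in a representation as an integer combination of rectangles. The weight bounds both the rank and the largest absolute entry. It is subadditive. It is also submultiplicative under entrywise products, because a product of rectangles is a rectangle.

If the inputs of a replaced gate have weight at most $W\ge1$, then its output has weight at most
$$
1+(1+2^{\tau+1}W)^E\le(2^{\tau+2}W)^E.
$$
Since $E=O(\tau^2)$, induction on the depth shows that $P$ has weight $2^{O(\tau^{2d+1})}$.

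The matrix $Z=1-2P$ has odd, hence nonzero, entries, and it equals $H_m$ on more than two thirds of the pairs. Theorem 2.1 gives $\sqrt m=O(\tau^{4d+2})$, that is,
$$
m=O\bigl((t\log t)^{16k+4}\bigr).
$$
As $16k+4\le20k$, this contradicts $m=t^{21k}$ for large $t$. ∎

## 6 Shortening the inputs

We now show that hardness on average survives the passage to a small random submatrix. It is important to sample at the level of the game. The rank bound in the preceding proof is $2^{t^{\Theta(k)}}$, so a submatrix that stayed rigid at that rank would be much too large.

Let $\Sigma=\{0,1\}^D$. A *referee* is a map $V\colon\Sigma\times\Sigma\to\{0,1,\bot\}$. For $f\colon X\times Y\to\{0,1\}$, put
$$
\operatorname{err}_V(f)=\min_{a\colon X\to\Sigma,\ b\colon Y\to\Sigma}\ \Pr_{x,y}\bigl[V(a(x),b(y))\ne f(x,y)\bigr],
$$
where $x$ and $y$ are uniform and independent. The following is a form of the subsampling theorem for free games [AIM14, Thm 45].

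**Lemma 6.1.** *Let $D$ exceed a suitable absolute constant, and let $M=D^3$. Draw $x_1,\dots,x_M\in X$ independently and uniformly, and define $f'\colon[M]\times Y\to\{0,1\}$ by $f'(i,y)=f(x_i,y)$. For each referee $V$, with probability at least $1-2^{-D}$,*
$$
\operatorname{err}_V(f')\ge\operatorname{err}_V(f)-\tfrac1{20}.
$$
*The same holds when columns are sampled instead of rows.*

*Proof.* Set $\gamma=1/100$ and $h=10^4D$. Let $\lambda(x,\alpha,y,\beta)$ be $1$ if $V(\alpha,\beta)\ne f(x,y)$, and $0$ otherwise. For a map $b\colon Y\to\Sigma$, define
$$
\varphi_b(x)=\min_{\alpha\in\Sigma}\ \mathbb E_y\,\lambda(x,\alpha,y,b(y))\in[0,1].
$$
Then $\mathbb E_x\,\varphi_b(x)\ge\operatorname{err}_V(f)$ for every $b$.

A *seed* is a tuple $\sigma=(i_1,\alpha_1,\dots,i_h,\alpha_h)\in([M]\times\Sigma)^h$. It determines a map $b_\sigma\colon Y\to\Sigma$, where $b_\sigma(y)$ is the lexicographically first $\beta$ that minimizes
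$$
\frac1h\sum_{l=1}^h\lambda(x_{i_l},\alpha_l,y,\beta).\tag{1}
$$

*Some seed is almost optimal for the sample.* Fix any $x_1,\dots,x_M$, and let $a\colon[M]\to\Sigma$ and $b\colon Y\to\Sigma$ attain $\operatorname{err}_V(f')$. Choose $i_1,\dots,i_h\in[M]$ independently and uniformly, and set $\alpha_l=a(i_l)$. Call $y$ *good* if, for all $\beta\in\Sigma$, the quantity (1) is within $\gamma$ of
$$
\frac1M\sum_{i=1}^M\lambda(x_i,a(i),y,\beta).\tag{2}
$$
A given $y$ fails to be good with probability at most $2^{D+1}\exp(-2D)\le\gamma$. So for some seed $\sigma$, all but a fraction $\gamma$ of the columns are good. For a good $y$, the value of (2) at $b_\sigma(y)$ exceeds its value at $b(y)$ by at most $2\gamma$. Averaging over all $y$ gives
$$
\frac1M\sum_{i=1}^M\varphi_{b_\sigma}(x_i)\le\operatorname{err}_V(f')+3\gamma.\tag{3}
$$

*With high probability, no seed does much better on the sample than on $X$.* Now fix a seed $\sigma$ before drawing the rows, and condition on $x_{i_1},\dots,x_{i_h}$. This determines $b_\sigma$, while at least $M-h$ rows remain independent and uniform. Except with probability $\exp(-2\gamma^2(M-h))$, the mean of $\varphi_{b_\sigma}$ over those rows is at least $\operatorname{err}_V(f)-\gamma$. Since $h/M\le\gamma$, this implies
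$$
\frac1M\sum_{i=1}^M\varphi_{b_\sigma}(x_i)\ge\operatorname{err}_V(f)-2\gamma.\tag{4}
$$
There are $(M2^D)^h=2^{O(D^2)}$ seeds, and each violates (4) with probability $2^{-\Omega(D^3)}$. Hence (4) holds for all seeds with probability at least $1-2^{-D}$. Together with (3), this proves the claim, as $5\gamma=1/20$. The statement for columns is symmetric. ∎

*Proof of Proposition 4.1.* Write $w=v^2$, and set
$$
t=w^2,\qquad m=t^{21k}=v^{84k},\qquad D=2^{kt}.
$$
View the elements of $\Sigma=\{0,1\}^D$ as Boolean functions on $\{0,1\}^{kt}$. For each of the $3^k$ patterns $\pi$ of length $k$, let $V_\pi(\alpha,\beta)$ be the outcome corresponding to the value $Q_1u_1\cdots Q_ku_k\;\alpha(u)\beta(u)$.

A $(k,t)$-game with pattern $\pi$ is precisely a pair of maps $x\mapsto A(x,\cdot)$ and $y\mapsto B(y,\cdot)$ into $\Sigma$. So $\operatorname{err}_{V_\pi}(f)$ is the least error of such a game for $f$. By Lemma 5.2, we have $\operatorname{err}_{V_\pi}(\mathrm{IP}_m)>1/5$ for all $\pi$.

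Apply Lemma 6.1 first to the rows and then to the columns. As $2\cdot3^k\cdot2^{-D}<1$, there are $x_1,\dots,x_M$ and $y_1,\dots,y_M$ such that the function
$$
f(i,j)=\mathrm{IP}_m(x_i,y_j)
$$
satisfies $\operatorname{err}_{V_\pi}(f)>1/10$ for all $\pi$. Thus no $(k,w^2)$-game computes $f$. Its inputs have $\log M=3kw^2$ bits.

On the other hand, Alice and Bob can privately replace $i$ and $j$ by $x_i$ and $y_j$. Every game for $\mathrm{IP}_m$ therefore yields a game for $f$ with the same moves. Lemma 5.1 provides the two required games, with $2\cdot84k+1=K$ moves of $v^2=w$ bits. ∎

## 7 From many alternations to one

So far, we have compared $k$ moves with $K$ moves. To reach a single level, we use a quantitative version of the usual collapse argument. It takes place on the small domain obtained in Section 6, so no further sampling is needed.

*Proof of Proposition 4.2.* Fix a large perfect square $w$, and let $f$ be the function from Proposition 4.1. All functions in this proof have the same domain as $f$. Let $\mathcal A(t)$ be the set of functions computed by an alternating $(k,t)$-game, and let
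$$
\mathcal D(t)=\{g: g\in\mathcal A(t)\text{ and }\neg g\in\mathcal A(t)\}.
$$
Assume for a contradiction that
$$
g\in\mathcal A(t)\ \text{ implies }\ \neg g\in\mathcal A(\lfloor t^{1+\delta}\rfloor),\qquad\text{for all }g\text{ and all }t\ge w.\tag{5}
$$

Consider functions $g_u\in\mathcal D(t)$ indexed by $u\in\{0,1\}^w$, and let $g=\bigvee_ug_u$.

- If $k$ is odd, the alternating pattern starts with $\exists$. Including $u$ in the first move shows that $g\in\mathcal A(t+w)$.
- If $k$ is even, the pattern starts with $\forall$. In the same way, $\neg g=\bigwedge_u\neg g_u\in\mathcal A(t+w)$.

In both cases, (5) gives $g\in\mathcal D(\lfloor(t+w)^{1+\delta}\rfloor)$. The same conclusion holds for $\bigwedge_ug_u$, because the sets $\mathcal D(\cdot)$ are closed under negation.

Every rectangle lies in $\mathcal D(w)$. Indeed, the rectangle itself needs no moves, and for its negation Eve uses her last move to name a rejecting party. The alternating $(K,w)$-game for $f$ expresses $f$ through $K$ layers of disjunctions and conjunctions over rectangles, each of fan-in $2^w$. Hence $f\in\mathcal D(t_K)$, where
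$$
t_0=w,\qquad t_{i+1}=\lfloor(t_i+w)^{1+\delta}\rfloor\le4\,t_i^{1+\delta}.
$$
It follows that $t_K=O(w^{(1+\delta)^K})$. Since $(1+\delta)^K\le\sqrt{\mathrm e}<2$, we have $t_K\le w^2$ for large $w$. This contradicts the choice of $f$.

Therefore (5) fails for some $t\ge w$ and some function $g$ with $3kw^2$-bit inputs. We pad these inputs to $3kt^2$ bits. As $w$ can be arbitrarily large, we obtain infinitely many $t$. ∎

## 8 Translating between games and protocols

It remains to move between the two models without changing the pattern.

### 8.1 Playing a game on a dumbbell

Adam and Chance cannot be expected to make the same move on both sides of a dumbbell. We therefore read their moves on the left side only, and let Eve carry the entire play across the wires in her last move.

*Proof of Proposition 4.3.* For width $p=4\kappa t$, divide the first $\kappa t$ port numbers into $\kappa$ consecutive *blocks* of size $t$. We describe a verifier of radius $3$ for one-bit certificates. It is defined on arbitrary graphs.

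- A node with no node of degree one within distance $2$ accepts exactly if its last certificate equals the last certificates of all its neighbors.
- A node of degree one examines the subgraph induced by the nodes at distance exactly $2$. It rejects unless this is a copy of a code graph on $4\kappa t$ nodes for some $t\in T$. Otherwise, it recovers the side, the string $z$ and the numbering, and computes the predicates $A,B$ of the game for $f_t$. For $i\in[\kappa]$, let $u_i$ be the string formed by the *last* certificates of the nodes in block $i$.
  - On the right side, the node accepts exactly if $B(z,u)=1$.
  - On the left side, it accepts exactly if $A(z,u)=1$ and, for every $i<\kappa$, the string formed by the *$i$-th* certificates of block $i$ is also $u_i$.
- All other nodes accept.

This verifier is computable, and its verdict does not depend on the identifiers.

Consider a dumbbell of width $4\kappa t$, with $t\in T$ and inputs $x,y$. The first rule applies precisely to the inner nodes, and the second precisely to the two leaves. For $i<\kappa$, the only part of move $i$ that is ever read is its restriction $u_i$ to block $i$ of the left ports. This restriction can be any $t$-bit string, and it is uniform if the move belongs to Chance.

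All nodes accept exactly if Eve's last move is constant along every wire, repeats $u_1,\dots,u_{\kappa-1}$ on the first $\kappa-1$ blocks, and places on block $\kappa$ a string $u_\kappa$ with $A(x,u)B(y,u)=1$. So the protocol has the same value as the game on $(x,y)$.

*Part 1.* Without moves of Chance, the value is $0$ or $1$ on every graph. Let $L$ be the set of all graphs on which it is $1$. This property is decidable, is decided by the protocol, and represents $(f_t)_{t\in T}$.

*Part 2.* With moves of Chance, graphs other than dumbbells could have intermediate values, so we must exclude them. Let $L$ consist of the dumbbells of width $4\kappa t$, for $t\in T$, whose inputs satisfy $f_t(x,y)=1$. This property is decidable.

We run the above verifier on the first bit of each certificate. In addition, Eve's last move tells every node its role (inner node, or port, hub or leaf of a given side), the identifiers of both hubs, and its distance from the left hub. Ports and inner nodes also receive the number of their wire. This takes $O(\log n)$ bits.

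The nodes check that neighbors agree on the two announced identifiers, and that each hub has the identifier announced for its side. Every node that is not a left hub checks that it has a neighbor with a smaller announced distance. As the graph is connected, these tests guarantee exactly one left hub and at most one right hub. The nodes further check the following conditions.

- A leaf has exactly one neighbor, which is a hub of its side.
- A hub is adjacent to exactly one leaf, and otherwise only to ports of its side. Their numbers identify the subgraph they induce with a code graph for that side.
- A port is adjacent to a hub of its side, to exactly one inner node, and otherwise only to ports of its side.
- An inner node has exactly two neighbors. Both are ports or inner nodes and carry the same number as the node itself.

Suppose that all tests succeed. By connectivity, there is no cycle of inner nodes. The path of inner nodes that leaves a port numbered $i$ must end at a different port numbered $i$, which can only lie on the other side. Hence both sides exist and have the same width, and the graph is a dumbbell.

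Conversely, on a dumbbell Eve can pass these additional tests regardless of the rest of the play. The value is thus unchanged on dumbbells and is $0$ on all other graphs. Dumbbells of other widths are rejected by their leaves. So the protocol decides $L$. ∎

**Remark 8.1.** The property constructed in Part 2 belongs to $\Lambda_1[n]$. Eve certifies that the graph is a dumbbell, and writes along wire $i$ the $i$-th row of the adjacency matrix of the left code graph. The inner nodes check that these rows are copied faithfully, the left leaf checks that they are correct, and the right leaf evaluates $f_t$. For $L''_k$, therefore, $k$ moves give no asymptotic saving over one, whereas $168k+1$ moves reduce the size from linear to logarithmic.

### 8.2 Cutting a dumbbell in two

*Proof of Proposition 4.4.* The graphs $G_{2r}(x,y)$ of width $p$ share one set of $n=(2r+2)p+4$ nodes. Fix identifiers for these nodes, independently of $x$ and $y$. Only the edges among the left ports depend on $x$, and only the edges among the right ports depend on $y$. Regard each move of the protocol as a string of $n\,s(n)$ bits.

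Assign to Bob the nodes within distance $r$ of some right port, and to Alice all other nodes. This partition does not depend on the inputs. Every left port is at distance at least $2r+1$ from every right port. Consequently, the views of Alice's nodes contain no right port, and the views of Bob's nodes contain no left port.

Given the moves $u$, Alice can thus determine from $x$ whether all her nodes accept. Let $A(x,u)$ be this predicate, and define $B(y,u)$ likewise for Bob. The product $A(x,u)B(y,u)$ is $1$ exactly when all nodes accept, so the game and the protocol have the same value. ∎

## 9 Perspectives

### 9.1 What happens on graphs of bounded degree?

Our dumbbells store $\Theta(n^2)$ bits in their edges, far more than the players can write down. A graph of bounded degree can be described completely within a single move. Separating all levels on such graphs therefore seems to require a different source of hardness.

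### 9.2 Are there natural separating properties?

The properties constructed here depend on a sampled submatrix, and the verifier finds that submatrix by exhaustive search. We do not know whether each level is separated from the previous one by a property decidable in polynomial time.

### 9.3 How much can a single move save?

Theorem 3.1 gives a gap of $n^{\Omega(1/k)}$ between consecutive levels. It is natural to ask whether the linear gap of Theorem 3.2 already occurs there. On the communication side, Proposition 4.2 separates each level from its complement by a polynomial amount. Strictness of the hierarchy of [BFS86] would require a superpolynomial gap, which our argument does not provide.
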